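\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\HF}{{\rm HF}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}

\title{Vertex Operators and the Ordered Phase\\ of the Six-Vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using the bosonized $q$-vertex operators of $U_q(\widehat{sl}_2)$, we prove
the corner transfer matrix formulas for the flat Gibbs states of the
six-vertex model in the whole antiferroelectric regime. Baxter's formulas for
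the spontaneous staggered polarization, and for the jumps of the magnetization
and the energy of the planar Potts model with $Q>4$, follow. The proof turns
the intertwining relations into identities between bounded operators and
combines them with reflection positivity.
\end{abstract}

\section{Introduction}

Baxter predicted closed formulas for the order parameters of two basic planar
lattice models. For the six-vertex model with $\Delta=-(x+x^{-1})/2$, $0<x<1$,
his value \cite{B1} of the spontaneous staggered polarization is
\begin{equation}\label{E:P}
{\cal P}=\prod_{k\geq1}\left(\frac{1-x^{2k}}{1+x^{2k}}\right)^2 .
\end{equation}
For the Potts model with $Q=(x+x^{-1})^2>4$ states, his value \cite{B3} of the
jump of the magnetization at the critical temperature is
\begin{equation}\label{E:M}
{\cal M}=\prod_{k\geq1}\frac{1-x^{4k-2}}{1+x^{4k}} .
\end{equation}
He also expressed the latent heat through ${\cal P}$ \cite{B2}. The $q$-vertex
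operator method \cite{DFJMN,JMMN,JM} extends (\ref{E:P}) to all local
correlation functions, which it writes as traces over the level one modules of
$U_q(\widehat{sl}_2)$. The equality of these traces with the probabilities of
the lattice model rests on a hypothesis: that the corner and half-line
transfer matrices have infinite volume limits acting on those modules.

Parts of this picture have been confirmed. Etingof \cite{E} studied the
asymptotics of long products of vertex operators. For the periodic XXZ chain
the formulas were rederived from the Bethe ansatz in \cite{IKMT,KMT}, and the
condensation of Bethe roots used there was proved in \cite{Ko}. On the
probabilistic side, the Potts transition was shown to be discontinuous for all
$Q>4$ in \cite{DGHMT}, where the correlation length was also computed (see
also \cite{RS,DLM}). Glazman and Peled \cite{GP} constructed the ordered Gibbs
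states of the six-vertex model, and N\'eel order for the XXZ chain was proved
in \cite{ADW}. These probabilistic results show that order is present but do
not give its value. We know of no earlier proof of (\ref{E:P}), (\ref{E:M}),
the latent heat or the trace formulas for the Gibbs states.

In this paper we prove these formulas, for all antiferroelectric weights and
all real $Q>4$. We also find the exact law of the height at a point, which is
a discrete Gaussian, and the law of the number of random-cluster loops around
a point.

Our treatment of vertex operators resembles that of Jing and Koyama
\cite{JK}. For $U_q(C_n^{(1)})$ at level $-1/2$ they write one component in
bosons, generate the others by $q$-commutators, and reduce everything to a few
intertwining relations and contraction functions. They also note that their
operators lack the invertibility found at level one. We work with
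$n=1$ at level one, where the bosonization is that of \cite{JMMN}, and we
exploit that invertibility. It makes the vertex operator unitary for a
suitable Hermitian form.

The new feature is that we never take a limit of transfer matrices. We use the
traces to define a measure, which a priori is only a complex measure on each
rectangle. Unitarity gives a bound on its total variation and makes it
reflection positive. Repeated reflections then force it to be a probability
measure. A second use of reflections identifies it with the ordered state.
The reflection technique is the chessboard estimate of \cite{FILS}, applied to
the Potts model for large $Q$ in \cite{KS}. The passage to random-cluster
loops is that of \cite{BKW}, in the probabilistic form used in \cite{GP,RS}.

We use the exponential decay of \cite{DGHMT,DLM} as an input, so we do not
give a new proof of the discontinuity. The spectrum of the quantum chain,
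which involves vertex operators of type II, is not treated.

Section 2 recalls the two lattice models. Section 3 recalls the bosonic
construction and states the main results. In section 4 we analyze the
intertwining relations, construct the measure, and reduce the main theorem to
one key relation. Section 5 proves that relation.

\section{The six-vertex and random-cluster models}

In this section we fix notation and quote the two probabilistic theorems that
we need. For a measure $\nu$ we write $\nu(f)$ for the integral of $f$.

\subsection{Height functions}

Fix $0<u<\la$, and put $x=e^{-\la}$, $Q=(x+x^{-1})^2$ and
$(z;p)_\infty=\prod_{k\geq0}(1-zp^k)$. Let
\begin{equation}\label{E:xi}
\xi(z)=\frac{(x^6z;x^4)_\infty}{(x^4z;x^4)_\infty},\qquad\mbox{so that}\qquad
(1-x^2z)\,\xi(z)\,\xi(x^{-2}z)=1 .
\end{equation}
For $0\leq\theta\leq\la$ set
$\rho(\theta)=2x\,\xi(e^{2\theta})\,\xi(e^{2\la-2\theta})>0$ and
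$$
a(\theta)=\rho(\theta)\sinh(\la-\theta),\qquad
b(\theta)=\rho(\theta)\sinh\theta,\qquad c(\theta)=\rho(\theta)\sinh\la .
$$
We write $a,b,c$ for the values at $\theta=u$. Up to a common factor, which
does not affect the model, these are all the positive triples with $a+b<c$.
We have $\Delta=(a^2+b^2-c^2)/2ab=-\cosh\la$.

A {\it height function} on a subset of $\Z^2$ is an integer valued function
$h$ that changes by $\pm1$ between nearest neighbours. Its increments are the
arrows of the six-vertex model. A point $p$ is even if $p_1+p_2$ is even, and
$h$ is {\it even} if it takes even values at even points. A {\it plaquette} is
a unit square, with corners SW, SE, NE, NW. Its weight $W$ is $a$ if the
heights at SW and NE differ, $b$ if the heights at NW and SE differ, and $c$
otherwise. A measure is {\it Gibbs} if the law of $h$ on any finite set, given
$h$ elsewhere, is proportional to $\prod W$. It is {\it extremal} if its tail
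$\sigma$-algebra is trivial.

\begin{theorem}[\cite{GP}]\label{T:GP}
For each $n\in\Z$, the finite volume measures on even height functions with
boundary values in $\{n,n+1\}$ converge to a Gibbs measure $\HF^{n,n+1}$,
independent of the sequence of domains. These limits are exactly the extremal
Gibbs measures on even height functions that are invariant under the
translations preserving parity.
\end{theorem}

It follows that $\HF^{n,n+1}$ is invariant under
\begin{equation}\label{E:flip}
h\longmapsto 2n+1-h(\,\cdot+(1,0)).
\end{equation}
Up to a shift of $h$ and a translation, all these states equal $\HF^{0,1}$.

\subsection{The Baxter--Kelland--Wu construction}

A {\it configuration} is a pair $(h,\eta)$, where $\eta$ selects in each
plaquette one diagonal, called {\it open}, whose ends have equal heights. If
that height is $j$ and the other corners have heights $k,l$, put
$$
\widetilde W=\left\{\begin{array}{ll}
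a\,e^{u(k+l-2j)/2}&\mbox{if NW--SE is open,}\\
b\,e^{(\la-u)(k+l-2j)/2}&\mbox{if SW--NE is open.}
\end{array}\right.
$$
Since $ae^{\pm u}+be^{\mp(\la-u)}=c$, summing $\widetilde W$ over $\eta$
gives $W$.

Deform the plaquettes into rhombi with angle $\pi u/\la$ at SW and NE. In each
rhombus draw circular arcs, through the midpoints of the sides, around the two
corners not on the open diagonal. The arcs join into disjoint smooth curves,
the {\it interfaces}. They separate the clusters of open diagonals. The height
is constant on each cluster and jumps by $\pm1$ across each interface. An arc
of angle $\pi\theta/\la$ contributes $e^{\pm\theta/2}$ to $\widetilde W$, with
the plus sign if its centre is on the higher side. A closed interface, or
{\it loop}, turns by $2\pi$ in total. It therefore contributes $e^{\la\sigma}$,
where its {\it sign} $\sigma=\pm1$ is the height just inside minus the height
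just outside. Summing over $\sigma$ gives $\sqrt Q$.

\subsection{Random-cluster measures}

The even points and the diagonals joining them form a square lattice $\LL$.
The odd points form its dual. We identify $\LL$ with $\Z^2$ by
$p\mapsto\frac12(p_1+p_2,p_1-p_2)$, and boxes in $\LL$ refer to these
coordinates. Let $N_a$ and $N_b$ count the open NW--SE and SW--NE diagonals.
By Euler's formula, the weight $a^{N_a}b^{N_b}\sqrt Q^{\,\#{\rm loops}}$
defines the random-cluster model on $\LL$ with cluster weight $Q$ and edge
weights $\sqrt Q\,a/b$ and $\sqrt Q\,b/a$. This model is critical. Let
$\phi^0$ and $\phi^1$ be its free and wired infinite volume measures. We refer
to \cite{Gr} for duality and comparison of boundary conditions.

\begin{theorem}[\cite{DGHMT} for $a=b$, \cite{DLM} in general]\label{T:decay}
There is $\gamma>0$ such that, for all $n\geq1$, the origin is joined to the
boundary of $[-n,n]^2$ with $\phi^0$-probability at most $e^{-\gamma n}$.
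\end{theorem}

By duality the odd clusters obey the same bound under $\phi^1$. So under
$\phi^1$ all interfaces are loops, and the number $N(p)$ of loops around a
point $p$ is finite. There is one infinite cluster, namely $\{p:N(p)=0\}$.

For $j\in\Z$ we define a measure $\nu_j$ on configurations. Sample $\eta$ from
$\phi^1$, give the infinite cluster height $j$, and give the loops independent
signs, equal to $\pm1$ with probability $e^{\pm\la}/\sqrt Q$. Then for $y>0$
\begin{equation}\label{E:nest}
\nu_j\big(y^{h(p)}\big)=y^j\,
\phi^1\Big(\big((x^{-1}y+xy^{-1})/\sqrt Q\big)^{N(p)}\Big).
\end{equation}
In particular $\nu_j(x^{2h(p)})=x^{2j}$.

Let $\Gamma$ be a simple circuit of $\LL$. Let $\nu_{j,\Gamma}$ be the law,
proportional to $\prod\widetilde W$, of the configuration inside $\Gamma$ when
$\Gamma$ is open and has height $j$. By section 2.2 it consists of the wired
measure inside $\Gamma$ and independent signs as above. Its odd clusters are
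stochastically dominated by those of $\phi^1$, so the loops around a given
point stay in a bounded region with high probability, uniformly in $\Gamma$.
Hence
\begin{equation}\label{E:conv}
\nu_{j,\Gamma}\longrightarrow\nu_j\qquad
\mbox{as the inside of $\Gamma$ exhausts the plane.}
\end{equation}

\section{Bosonic construction and $q$-vertex operators}

In this section we recall the level one modules and their vertex operators,
and state our results.

\subsection{The quantum affine algebra and its level one modules}

Let $U=U_q(C_1^{(1)})=U_q(\widehat{sl}_2)$ with $q=-x$. It has generators
$e_i,f_i,t_i^{\pm1}$ $(i=0,1)$ and comultiplication
$$
t_i\mapsto t_i\otimes t_i,\qquad e_i\mapsto e_i\otimes1+t_i\otimes e_i,\qquad
f_i\mapsto f_i\otimes t_i^{-1}+1\otimes f_i .
$$
Let $V(\Lambda_i)$ be the irreducible module with highest weight $\Lambda_i$
and highest weight vector $|i\rangle$. Put
${\cal F}=V(\Lambda_0)\oplus V(\Lambda_1)$. The principal grading $D$ is
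defined by $D|i\rangle=0$ and $[D,f_k]=f_k$. Let ${\cal F}_m$ be the subspace
on which $t_1=q^m$.

\begin{theorem}[\cite{FJ}]\label{T:FJ}
We have $V(\Lambda_i)=\bigoplus_{m\equiv i\,(2)}{\cal F}_m$. Each ${\cal F}_m$
is a Fock space for bosons $\beta_k$ $(k\neq0)$, which we normalize by
$$
[\beta_k,\beta_{-l}]=\delta_{kl}\frac{x^{2k}}{k(1+x^{2k})},\qquad
[D,\beta_{-k}]=2k\beta_{-k}\qquad(k,l>0).
$$
Its vacuum has degree $m(m-1)/2$.
\end{theorem}

We give ${\cal F}$ the Hermitian form for which the $|i\rangle$ have norm one,
the two summands are orthogonal, $t_i^\dagger=t_i$ and
$f_i^\dagger=qt_i^{-1}e_i$. Distinct weight spaces and distinct degrees are
orthogonal.

\begin{lemma}\label{L:pos}
This form is positive definite.
\end{lemma}
\pf It is nondegenerate, since the $V(\Lambda_i)$ are irreducible. Consider
the Gram matrix of the monomials $f_{i_1}\cdots f_{i_n}|i\rangle$ of a fixed
weight and degree. It is real, symmetric and continuous in $q\in(-1,0)$. Its
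rank does not depend on $q$, by Theorem \ref{T:FJ}, so neither does its
signature. Up to an even power of $q$, it is the Gram matrix for Kashiwara's
form $f_i^\dagger=q^{-1}t_ie_i$. The crystal basis is orthonormal for that
form at $q=0$ \cite{Ka}. So the matrix is positive semidefinite for small
$|q|$, and hence for all $q\in(-1,0)$. \qed

Let ${\cal H}$ be the Hilbert space completion of ${\cal F}$, and let $P_m$ be
the projection onto the closure of ${\cal F}_m$. For $\theta>0$ the operator
$A_\theta=e^{-\theta D}$ is a positive injective contraction of trace class.
Put $Z=\tr A_{2\la}$. By Theorem \ref{T:FJ},
\begin{equation}\label{E:char}
\tr(A_{2\la}P_m)=x^{m(m-1)}/(x^4;x^4)_\infty .
\end{equation}

\subsection{$q$-vertex operators}

The evaluation module $V_\zeta$ has basis $v_+,v_-$, with
$t_1v_\pm=q^{\pm1}v_\pm$ and $t_0=t_1^{-1}$. The nonzero actions of the other
generators are
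$$
e_1v_-=\zeta v_+,\quad e_0v_+=\zeta v_-,\quad
f_1v_+=\zeta^{-1}v_-,\quad f_0v_-=\zeta^{-1}v_+ .
$$
We write $[X,Y]_p=XY-pYX$.

\begin{theorem}[\cite{FR,DFJMN,JMMN}, see \cite{JM}]\label{T:VO}
There are unique $U$-linear maps
$\Phi(\zeta)=\sum_\ep\Phi_\ep(\zeta)\otimes v_\ep:
V(\Lambda_i)\to V(\Lambda_{1-i})\widehat\otimes V_\zeta$ with
$\langle1|\Phi_-(\zeta)|0\rangle=\langle0|\Phi_+(\zeta)|1\rangle=1$. They
satisfy $\Phi_\ep(\zeta)=\zeta^D\Phi_\ep(1)\zeta^{-D}$. On ${\cal F}_m$,
\begin{equation}\label{E:boson}
\Phi_-(\zeta)=c_m\,\zeta^m
\exp\Big(\sum_{k>0}\beta_{-k}\zeta^{2k}\Big)
\exp\Big(-\sum_{k>0}\beta_k\zeta^{-2k}\Big)\,e^{\alpha/2},
\end{equation}
where $c_m\neq0$ is a constant and $e^{\alpha/2}$ identifies the Fock spaces
${\cal F}_m$ and ${\cal F}_{m+1}$. The other component is
$\Phi_+(\zeta)=\zeta[\Phi_-(\zeta),f_1]_q$.
\end{theorem}

For $0\leq\theta\leq\la$ we put
$$
T(\theta)=\xi(x^{-2})^{-1/2}\big(\Phi_+(e^\theta)+\Phi_-(e^\theta)\big).
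$$
A {\it word} of length $n$ is a sequence of integers $w=(w_0,\dots,w_n)$ with
$|w_j-w_{j-1}|=1$. Its reversal is denoted by $\bar w$. We set
$$
T_\theta[w]=P_{w_0}T(\theta)P_{w_1}\cdots T(\theta)P_{w_n},\qquad
S[w]=T_0[w].
$$

\subsection{Main results}

Let $h$ be a height function on a rectangle $R\subset\Z^2$, which may be a
segment or a point. Read the boundary counterclockwise from the SW corner.
This gives words $w^1,w^2,w^3,w^4$ on the bottom, right, top and left sides.
Define
\begin{equation}\label{E:G}
G(h)=\frac1Z\tr\big(A_u\,T_u[w^1]\,A_{\la-u}\,T_{\la-u}[w^2]\,
A_u\,T_u[w^3]\,A_{\la-u}\,T_{\la-u}[w^4]\big).
\end{equation}

\begin{theorem}\label{T:main}
1) The $T(\theta)$ extend to bounded operators on ${\cal H}$, so that
(\ref{E:G}) is well defined.

2) For every even height function $h_0$ on a rectangle $R$,
$$
\HF^{0,1}(h|_R=h_0)=2\,G(h_0)\prod_{{\rm plaquettes\ of\ }R}W .
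$$
In particular, for every word $w$ with $w_0$ even,
\begin{equation}\label{E:row}
\HF^{0,1}\big(h(j,0)=w_j,\ 0\leq j\leq n\big)
=\frac2Z\tr\big(A_{2\la}S[w]^*S[w]\big).
\end{equation}

3) The same formulas hold for the heights under $\nu_0$.
\end{theorem}

The proof occupies sections 4 and 5. Summed over translates of $w$ by even
integers, the right side of (\ref{E:row}) is the trace that was proposed for
the arrow correlations, and evaluated as a multiple integral, in \cite{JMMN}.

\begin{cor}\label{C:six}
Under $\HF^{0,1}$, the height at a point $p$ takes each value
$m\equiv p_1+p_2\pmod2$ with probability
\begin{equation}\label{E:gauss}
x^{m(m-1)}\Big/\sum_{n\geq0}x^{n(n+1)} .
\end{equation}
If $p$ is even and $p'$ is adjacent to $p$, the mean of the arrow $h(p')-h(p)$
is Baxter's ${\cal P}$.
\end{cor}
\pf Take $R=\{p\}$ and use (\ref{E:char}). Each parity class of $m$ gives each
value $m(m-1)=n(n+1)$, $n\geq0$, exactly once, and (\ref{E:gauss}) follows.
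Now $h(p')$ has the law of $1-h(p)$, and $1-2m=(-1)^n(2n+1)$ for even $m$. By
the identities of Jacobi and Gauss, the mean arrow is
$$
\frac{\sum_{n\geq0}(-1)^n(2n+1)x^{n(n+1)}}{\sum_{n\geq0}x^{n(n+1)}}
=\frac{(x^2;x^2)_\infty^3}{(x^2;x^2)_\infty(-x^2;x^2)_\infty^2}={\cal P}.
$$
\qed

\begin{cor}\label{C:potts}
For every real $Q>4$ and every complex $y\neq0$,
\begin{equation}\label{E:loops}
\phi^1\Big(\big((y+y^{-1})/\sqrt Q\big)^{N(0)}\Big)
=\frac{(x^2;x^4)_\infty}{(x^4;x^4)_\infty}\sum_{n\in\Z}x^{4n^2}y^{2n}.
\end{equation}
In particular $\phi^1(0\leftrightarrow\infty)={\cal M}$. If $a=b$, every edge
$e$ satisfies
$$
\phi^1(e\mbox{ \rm open})=1-\phi^0(e\mbox{ \rm open})
=\frac12\Big(1+{\cal P}\tanh\frac\la2\Big).
$$
\end{cor}
\pf For $y>0$, put $xy$ for $y$ in (\ref{E:nest}) and use (\ref{E:gauss}).
This gives (\ref{E:loops}). The generating function of $N(0)$ is therefore
entire, and (\ref{E:loops}) holds for all $y\neq0$. At $y=\sqrt{-1}$ the left
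side is $\phi^1(N(0)=0)$. The right side is
$(x^2;x^4)_\infty/(-x^4;x^4)_\infty={\cal M}$.

Let $a=b$. In a plaquette, let $d$ be the mean height of the odd corners minus
that of the even corners, so that $\nu_0(d)={\cal P}$. If $h$ is constant on
both diagonals, then $d=\pm1$, and given $h$ the even diagonal is open with
probability $\frac12(1+d\tanh\frac\la2)$. Otherwise $d=0$, and the even
diagonal is open exactly when the odd corners have different heights. By
(\ref{E:flip}), the odd corners of a plaquette differ with the same
probability as the even corners of its right neighbour, and conversely.
Averaging over these two plaquettes gives the formula for $\phi^1$, because
all edges are equivalent when $a=b$. The formula for $\phi^0$ follows by
duality. \qed

Let $Q\geq5$ be an integer. By the Edwards--Sokal coupling \cite{Gr},
$\phi^1(0\leftrightarrow\infty)$ is the magnetization of an ordered Potts state
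at the critical temperature. The jump of the edge density, divided by the
critical edge parameter, is the jump of the energy per bond. So Corollary
\ref{C:potts} contains the formulas of \cite{B2,B3}.

\section{Analysis of the intertwining relations}

Let $\ep=+$ if $i=1$ and $\ep=-$ if $i=0$. The $U$-linearity of $\Phi(\zeta)$
amounts to the relations
\begin{eqnarray}
&&t_i\Phi_{\pm\ep}(\zeta)t_i^{-1}=q^{\mp1}\Phi_{\pm\ep}(\zeta),\label{E:R1}\\
&&[\Phi_{-\ep}(\zeta),e_i]=0,\qquad\quad\
[\Phi_\ep(\zeta),e_i]=\zeta t_i\Phi_{-\ep}(\zeta),\label{E:R2}\\
&&[\Phi_\ep(\zeta),f_i]_{q^{-1}}=0,\qquad
[\Phi_{-\ep}(\zeta),f_i]_q=\zeta^{-1}\Phi_\ep(\zeta).\label{E:R3}
\end{eqnarray}
In particular $\Phi_\pm$ changes the index $m$ by $\mp1$.

\begin{lemma}\label{L:top}
For $v\in V(\Lambda_i)$ and $v'\in V(\Lambda_j)$ there is $X\in U$ such that
$\langle v'|\Theta|v\rangle=X\langle j|\Theta|i\rangle$ for every $U$-module
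$V'$ and every $U$-linear map
$\Theta:V(\Lambda_i)\to V(\Lambda_j)\widehat\otimes V'$.
\end{lemma}
\pf The comultiplication gives
\begin{eqnarray*}
\langle v'|\Theta|f_kv\rangle&=&t_k^{-1}\langle f_k^\dagger v'|\Theta|v\rangle
+f_k\langle v'|\Theta|v\rangle,\\
\langle e_k^\dagger v'|\Theta|i\rangle&=&-e_k\langle t_kv'|\Theta|i\rangle .
\end{eqnarray*}
The first formula reduces the claim to $v=|i\rangle$. Since
$e_k^\dagger=q^{-1}f_kt_k$, the second reduces it to $v'=|j\rangle$. \qed

The relations in the next proposition are known \cite{DFJMN,JM}. We derive
them because the constants and the domain of convergence matter here.

\begin{prop}\label{P:alg}
Let $z=\zeta_2^2/\zeta_1^2$. Every matrix coefficient of
$\Phi_\ep(\zeta_1)\Phi_{\ep'}(\zeta_2)$ is $\xi(z)$ times a Laurent polynomial
in $\zeta_1,\zeta_2$, and so converges for $0<|z|<x^{-4}$. For $\zeta>0$ and
$0\leq\theta\leq\la$, the following hold between matrix coefficients:
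\begin{eqnarray}
\Phi_\ep(\zeta)^\dagger&=&\Phi_{-\ep}(x^{-1}\zeta^{-1}),\label{E:adj}\\
\Phi_\ep(1)\Phi_{-\ep'}(x^{-1})&=&\xi(x^{-2})\,\delta_{\ep\ep'},\label{E:inv}\\
\Phi_\ep(1)\Phi_\ep(e^\theta)&=&a(\theta)\Phi_\ep(e^\theta)\Phi_\ep(1),
\label{E:ex1}\\
\Phi_\ep(1)\Phi_{-\ep}(e^\theta)&=&c(\theta)\Phi_\ep(e^\theta)\Phi_{-\ep}(1)
+b(\theta)\Phi_{-\ep}(e^\theta)\Phi_\ep(1).\label{E:ex2}
\end{eqnarray}
\end{prop}
\pf Take adjoints in (\ref{E:R1})--(\ref{E:R3}). One finds that the operators
$\Phi_{-\ep}(\zeta)^\dagger$ satisfy the same relations, with $\zeta$ replaced
by $-q^{-1}\zeta^{-1}$. They also have the same normalization. This proves
(\ref{E:adj}).

Put $F_{\ep\ep'}=\langle0|\Phi_\ep(\zeta_1)\Phi_{\ep'}(\zeta_2)|0\rangle$. Only
$F_{+-}$ and $F_{-+}$ are nonzero. Moving $f_1$, and then $e_0$, through
$\Phi_-(\zeta_1)\Phi_-(\zeta_2)$ gives
$$
F_{-+}=x\frac{\zeta_2}{\zeta_1}F_{+-},\qquad
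\langle0|e_0\Phi_-(\zeta_1)\Phi_-(\zeta_2)|0\rangle=x\zeta_1(1-x^2z)F_{+-}.
$$
The functional $\langle0|e_0$ picks out the vacuum component in ${\cal F}_2$.
By (\ref{E:boson}), the last matrix coefficient is therefore a constant
multiple of $\zeta_1$ times the contraction function
$$
\exp\Big(-\sum_{k>0}\frac{x^{2k}z^k}{k(1+x^{2k})}\Big)=(1-x^2z)\,\xi(z).
$$
As $F_{+-}$ has constant term $1$, we get $F_{+-}=\xi(z)$. On $V(\Lambda_1)$
the same holds with $+$ and $-$ exchanged, by the symmetry
$0\leftrightarrow1$. The first assertion now follows from Lemma \ref{L:top}.

The vector $v_+\otimes v_-+v_-\otimes v_+$ spans a trivial submodule of
$V_1\otimes V_{1/x}$. So the two sides of (\ref{E:inv}) are components of
$U$-linear maps. Their highest coefficients agree, and Lemma \ref{L:top}
applies.

Finally, the six-vertex $R$-matrix
$$
v_\ep\otimes v_\ep\mapsto a(\theta)\,v_\ep\otimes v_\ep,\qquad
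v_\ep\otimes v_{-\ep}\mapsto c(\theta)\,v_\ep\otimes v_{-\ep}
+b(\theta)\,v_{-\ep}\otimes v_\ep
$$
is a $U$-linear map $V_{e^\theta}\otimes V_1\to V_1\otimes V_{e^\theta}$. By
(\ref{E:xi}),
$$
c(\theta)+xe^{-\theta}b(\theta)=\frac{\xi(e^{2\theta})}{\xi(e^{-2\theta})},
\qquad
b(\theta)+xe^{-\theta}c(\theta)
=xe^\theta\,\frac{\xi(e^{2\theta})}{\xi(e^{-2\theta})}.
$$
These identities say that (\ref{E:ex1}) and (\ref{E:ex2}) hold for the highest
coefficients. Lemma \ref{L:top} applies again. \qed

\begin{prop}\label{P:op}
The operators $T(\theta)$, $0\leq\theta\leq\la$, are bounded, and
$\|T_\theta[w]\|\leq1$ for all words $w$. For $0\leq\theta'\leq\theta\leq\la$,
and for words $w,w'$ of equal length,
\begin{eqnarray}
&&T_\theta[w]^*=T_{\la-\theta}[\bar w],\qquad
A_{\theta'}T_\theta[w]=T_{\theta-\theta'}[w]A_{\theta'},\label{E:cross}\\
&&S[w]S[w']^*=\delta_{ww'}P_{w_0},\qquad
\sum_{k=l\pm1}S[k,l]^*S[k,l]=P_l.\label{E:unit}
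\end{eqnarray}
For a word $w$ of length $n$ and $w'_0=w_0\pm1$,
\begin{equation}\label{E:train}
S[w'_0,w_0]\,T_u[w]=\sum_{w'_1,\dots,w'_n}\Big(\prod W\Big)\,
T_u[w']\,S[w'_n,w_n].
\end{equation}
Here the sum is over the height functions on a row of $n$ plaquettes with top
side $w$ and bottom side $w'$, both read from left to right.
\end{prop}
\pf Write $\Psi_\ep(\zeta)=\xi(x^{-2})^{-1/2}\Phi_\ep(\zeta)$. We have
$b(\la)=c(\la)=1$ by (\ref{E:xi}). So (\ref{E:inv}), together with
(\ref{E:ex2}) at $\theta=\la$, gives
$\sum_\ep\Psi_{-\ep}(x^{-1})\Psi_\ep(1)=1$. By (\ref{E:adj}) and Lemma
\ref{L:pos}, this says that
$$
\sum_\ep\|\Psi_\ep(1)v\|^2=\|v\|^2\qquad(v\in{\cal F}).
$$
Thus $\Psi_\ep(1)$ is a contraction, and so is its adjoint
$\Psi_{-\ep}(x^{-1})$.

For $v,v'\in{\cal F}$, the function $\langle v'|\Psi_\ep(\zeta)|v\rangle$ is a
Laurent polynomial in $\zeta$. Since $\zeta^D$ is unitary for $|\zeta|=1$, it
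is bounded by $\|v\|\,\|v'\|$ on the circles $|\zeta|=1$ and $|\zeta|=x^{-1}$.
By the maximum principle, $\Psi_\ep(e^\theta)$ is a contraction for
$0\leq\theta\leq\la$. Each $P_kT(\theta)P_l$ is a block of one of these
operators, which gives the norm bounds.

The matrix coefficients of a product of two of these bounded operators are the
convergent series of Proposition \ref{P:alg}. So its relations are operator
identities. Now (\ref{E:cross}) follows from (\ref{E:adj}) and homogeneity,
and (\ref{E:unit}) from the two inversion relations. For $n=1$,
(\ref{E:train}) is (\ref{E:ex1}) and (\ref{E:ex2}) at $\theta=u$. The general
case follows by iteration. \qed

This proves part 1) of Theorem \ref{T:main}. For a configuration $(h,\eta)$ on
a rectangle $R$, with $h$ of either parity, we now put
$$
\mu_R(h,\eta)=G(h)\prod_{{\rm plaquettes\ of\ }R}\widetilde W .
$$
The product in (\ref{E:G}) begins with $A_uP_m$, where $m$ is the height at
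the SW corner, and its other factors are contractions. Hence
\begin{equation}\label{E:C0}
\sum_{j\in\Z}|G(h+j)|\leq C_0:=Z^{-1}\tr A_u ,
\end{equation}
and $\mu_R$ is a finite complex measure. By cyclicity of the trace, the
definition is unchanged if we make a quarter turn of the lattice and replace
$u$ by $\la-u$.

\begin{prop}\label{P:cons}
The measures $\mu_R$ have total mass $1$ and are consistent under restriction
to smaller rectangles. On a horizontal segment, a word $w$ has mass
$Z^{-1}\tr(A_{2\la}S[w]^*S[w])$.
\end{prop}
\pf By the quarter turn symmetry, it suffices to add one row below a rectangle
with bottom word $w$. Let $w'$ be the new bottom word. In (\ref{E:G}), the
factor $A_uT_u[w]A_{\la-u}$ is replaced by
$$
T_{\la-u}[w_0,w'_0]\,A_u\,T_u[w']\,A_{\la-u}\,T_{\la-u}[w'_n,w_n].
$$
By (\ref{E:cross}) this equals
$$
A_u\,S[w'_0,w_0]^*\,T_u[w']\,S[w'_n,w_n]\,A_{\la-u}.
$$
Multiply by the weights of the new plaquettes. Sum over $w'_1,\dots,w'_n$
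using (\ref{E:train}), and then over $w'_0$ using (\ref{E:unit}). The result
is the original factor $A_uT_u[w]A_{\la-u}$. This proves consistency.

On a single point the total mass is $Z^{-1}\tr A_{2\la}=1$. On a segment,
(\ref{E:cross}) gives $G=Z^{-1}\tr(S[w]A_\la S[\bar w]A_\la)$ and
$S[\bar w]A_\la=A_\la S[w]^*$. This gives the last assertion. \qed

So $\mu(f)=\mu_R(f)$ is well defined for every bounded local function $f$, and
$\mu$ is invariant under all translations. To show that $\mu$ is positive we
need two lemmas. Let $\Xi_L$ be the sum of $\prod W$ over the height functions
on a square of side $L$, taken modulo additive constants.

\begin{lemma}\label{L:growth}
As $L\to\infty$ through the powers of $2$, we have
$\limsup L^{-2}\log\Xi_L\leq0$.
\end{lemma}
\pf Consider a rectangle of width $m$ and height $L$. Let $w',w$ be its bottom
and top words, read to the right. Let $\ell,r$ be its left and right words,
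read upwards. Write $\Xi(\ell,w,w',r)$ for the partition function with this
boundary. Applying (\ref{E:train}) $L$ times gives
$$
S[\ell]\,T_u[w]=\sum_{w',r}\Xi(\ell,w,w',r)\,T_u[w']\,S[r].
$$
Multiply on the right by $S[r]^*$ for one fixed $r$. By (\ref{E:unit}),
\begin{equation}\label{E:norm}
\Big\|\sum_{w'}\Xi(\ell,w,w',r)\,T_u[w']\Big\|\leq1 .
\end{equation}

We may assume $w'_0=0$, since $\Xi$ is unchanged by a shift of all heights.
The $2^m$ operators $S[w']$ with $w'_0=0$ are linearly independent, by
(\ref{E:unit}). So are the $T_u[w']$, because $A_uT_u[w']=S[w']A_u$ and $A_u$
has dense range. Hence (\ref{E:norm}) implies $\Xi(\ell,w,w',r)\leq C_m$, with
a constant that does not depend on $L$ or on the boundary words.

There are at most $4^{m+L}$ boundaries modulo constants. Let $m$ be a power of
$2$, and cut the square into $L/m$ strips of width $m$. This gives
$\Xi_L\leq(C_m4^{m+L})^{L/m}$. The upper limit is thus at most $m^{-1}\log4$,
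and $m$ can be arbitrarily large. \qed

A {\it mirror} is a line of slope $\pm1$ through points of $\Z^2$. A function
$f$ {\it lives on} a closed set if it depends only on the heights at the
points of the set and on $\eta$ in the plaquettes with centre in the set. If
$\tau$ is the reflection in a mirror, we put $f^\tau=\overline{f\circ\tau}$.

\begin{lemma}\label{L:RP}
If a bounded local function $f$ lives on one closed side of a mirror, then
$|\mu(f)|^2\leq\mu(ff^\tau)$.
\end{lemma}
\pf By the quarter turn symmetry we may take the mirror to be the SW--NE
diagonal of a large square $R$. Fix the heights on the mirror, and fix $\eta$
in the plaquettes that it bisects. The rest of a configuration is a pair
$(\kappa,\kappa')$, where $\kappa$ is the part below the mirror and $\kappa'$
is the reflection of the part above. We claim that $\mu_R$ is a positive
semidefinite kernel in $(\kappa,\kappa')$. It is a product of three kinds of
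factors.

First, let $w^1,w^2$ be the bottom and right words of $\kappa$, and put
$$
Y_\kappa=A_{u/2}\,T_u[w^1]\,A_{\la-u}\,T_{\la-u}[w^2]\,A_{u/2}.
$$
By (\ref{E:cross}), $G=Z^{-1}\tr(Y_\kappa Y_{\kappa'}^*)$, which is a Gram
kernel.

Second, $\tau$ preserves $\widetilde W$. So the plaquettes that are not
bisected contribute a positive function of $\kappa$ times the same function of
$\kappa'$.

Third, consider a bisected plaquette with heights $k,k'$ at the corners off
the mirror. If its open diagonal lies in the mirror and has height $j$, it
contributes $b\,e^{(\la-u)(k-j)/2}e^{(\la-u)(k'-j)/2}$. Otherwise it
contributes $\delta_{kk'}$ times a positive function of $k$.

All these kernels are positive semidefinite, and the claim follows from
Schur's product theorem. Hence $(f,g)\mapsto\mu(fg^\tau)$ is a positive
semidefinite Hermitian form on the functions living on one side. Apply the
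Cauchy--Schwarz inequality with $g=1$. \qed

Let ${\cal B}$ be a box $[0,r]\times[0,r']$ of $\LL$, or a translate of one.
Its sides lie on mirrors. Let $f$ live on ${\cal B}$ and let $M$ be a power of
$2$. Reflect repeatedly, doubling the box each time, until it has become a box
${\cal B}_M$ of size $Mr\times Mr'$. We obtain a function $f_M$ that is a
product of $M^2$ reflected copies of $f$ or $\bar f$. By Lemma \ref{L:RP},
\begin{equation}\label{E:chess}
|\mu(f)|^{M^2}\leq\mu(f_M).
\end{equation}
For fixed ${\cal B}$, the plaquettes meeting ${\cal B}_M$ lie in a square $R$
whose side $L$ is a power of $2$ with $L=O(M)$.

\begin{prop}\label{P:prob}
Every $\mu_R$ is a probability measure. Hence $\mu$ extends to a translation
invariant probability measure on configurations in $\Z^2$, which is Gibbs for
the weights $\widetilde W$.
\end{prop}
\pf Let $f$ be local with $|f|\leq1$. By (\ref{E:chess}) and (\ref{E:C0}),
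$|\mu(f)|^{M^2}\leq C_0\Xi_L$. Lemma \ref{L:growth} gives $|\mu(f)|\leq1$. So
each $\mu_R$ has total variation at most $1$ and total mass $1$. It is
therefore positive. The extension exists by Kolmogorov's theorem. The Gibbs
property holds because $G$ depends only on the boundary heights. \qed

By (\ref{E:char}), the event that $h$ is even has $\mu$-measure $1/2$. Let
$\mu^{\rm ev}$ be $\mu$ conditioned on this event. The rest of Theorem
\ref{T:main} reduces to the key relation
\begin{equation}\label{E:key}
\mu^{\rm ev}=\nu_0,\qquad\mbox{and this measure has trivial tail.}
\end{equation}
Indeed, (\ref{E:key}) and Proposition \ref{P:cons} give part 3). By Theorem
\ref{T:GP}, the law of $h$ under $\mu^{\rm ev}$ is then $\HF^{n,n+1}$ for some
$n$. The mean of $h(0,0)+h(1,0)$ is $2n+1$ by (\ref{E:flip}), and it is $1$ by
(\ref{E:char}). So $n=0$, which gives part 2).

\section{Proof of $\mu^{\rm ev}=\nu_0$}

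We first use reflections to show that $\mu$ has no infinite interface. This
makes $\mu$ a mixture of the $\nu_j$ and their translates. We then use the
intertwining relations again to show that only $j=0$ occurs.

Let ${\cal B}=[0,r]\times[0,r']$ be a box of $\LL$. Choose a vertex and an
edge on its left side, and a vertex and an edge on its right side. Let
${\cal E}$ be the event that both of the following paths exist. The first is
an open path of $\LL$ in ${\cal B}$ joining the two vertices. The second is an
open path of the odd lattice, with all its edges centred in ${\cal B}$, whose
first and last edges cross the two chosen edges.

\begin{lemma}\label{L:cross}
We have $\mu({\cal E})\leq e^{-\gamma r/2}$. The same holds for translates of
${\cal B}$, and with the two coordinates exchanged.
\end{lemma}
\pf If $f$ is the indicator of ${\cal E}$, then $f_M$ is the indicator of an
event ${\cal E}_M$. On ${\cal E}_M$ the reflected paths join up. So each of
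the $M$ rows of boxes in ${\cal B}_M$ is crossed from left to right by an even
path and by an odd path. The odd crossings in rows $2,4,\dots$ separate the
even crossings in rows $1,3,\dots$. Hence the open subgraph of ${\cal B}_M$
has at least $M/2$ distinct clusters that join its left and right sides.

We first bound the probability of this under the free measure
$\phi^0_{{\cal B}_M}$. There are at most $2^{Mr'+1}$ ways to choose $M/2$
starting vertices on the left side. Reveal their clusters one at a time. Given
the clusters already revealed, the remaining edges follow a free measure on a
subgraph, which is dominated by $\phi^0$. By Theorem \ref{T:decay},
\begin{equation}\label{E:free}
\phi^0_{{\cal B}_M}({\cal E}_M)\leq2^{Mr'+1}e^{-\gamma rM^2/2}.
\end{equation}

Next we compare with $\mu$, on the square $R$ of side $L=O(M)$. Let
$\Omega(\eta)$ be the sum of $\prod\widetilde W$ over the $h$ on $R$
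compatible with $\eta$, modulo constants. Then $\sum_\eta\Omega(\eta)=\Xi_L$.
To choose $h$ is to choose, independently, the jump across each interface.
Each loop contributes $\sqrt Q$ to $\Omega$. There are $O(L)$ other
interfaces. Each is a simple curve with both ends on the boundary of a
parallelogram, so its total turning is bounded, and it contributes a factor
between $1$ and a constant. Thus
$$
\Omega(\eta)=e^{O(L)}a^{N_a}b^{N_b}\sqrt Q^{\,\#{\rm loops}}
$$
uniformly in $\eta$. So $\Omega/\Xi_L$ is within a factor $e^{O(L)}$ of the
free random-cluster measure on the even diagonals of $R$. The marginal of that
measure on ${\cal B}_M$ is within a factor $Q^{O(L)}$ of
$\phi^0_{{\cal B}_M}$, since changing the boundary condition changes the
number of clusters by $O(L)$. By (\ref{E:chess}) and (\ref{E:C0}),
$$
\mu({\cal E})^{M^2}\leq\mu({\cal E}_M)
\leq C_0\sum_{\eta\in{\cal E}_M}\Omega(\eta)
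\leq C_0\,\Xi_L\,e^{O(L)}\phi^0_{{\cal B}_M}({\cal E}_M).
$$
Insert (\ref{E:free}) and Lemma \ref{L:growth}, take the $M^2$-th root, and
let $M\to\infty$. \qed

\begin{lemma}\label{L:one}
Almost surely under $\mu$ there is exactly one infinite cluster of open
diagonals, and every finite set is surrounded by a circuit of this cluster.
\end{lemma}
\pf Distances are taken in the maximum norm of $\LL$. Suppose that an
interface passes within distance $1$ of $p\in\LL$ and reaches distance $r+3$
from $p$. Follow it until it first does so, say on the right. Along its two
sides run an open even path and an open odd path, each within distance $1$ of
it. Both paths cross the box $p+[2,r+2]\times[-r-4,r+4]$ from left to right.
Summing Lemma \ref{L:cross} over the endpoints and the four directions, we see
that such an interface exists with probability at most
$4(2r+9)^4e^{-\gamma r/2}$.

Hence all interfaces are loops. A loop around the origin passes within
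distance $1$ of some point $(n,0)\in\LL$ with $n\geq0$, and reaches distance
at least $n$ from that point. By the Borel--Cantelli lemma, only finitely many
loops surround the origin. The cluster just outside the last of them (the
cluster of the origin, if there are none) is infinite. Two distinct infinite
clusters cannot be separated by a loop, so the infinite cluster is unique.

The other sublattice thus has no infinite cluster. By planar duality, every
finite set is surrounded by an open circuit in the sublattice of the infinite
cluster. All large such circuits meet the infinite cluster, and so belong to
it. \qed

Let $H$ be the height of the infinite cluster. Let ${\cal T}_j$ be the tail
event that $\LL$ contains an infinite open path of height $j$. Up to a null
set, $\{H=j\}$ is the disjoint union of ${\cal T}_j$ and its translate by
$(1,0)$.

\begin{lemma}\label{L:mix}
For every local event ${\cal E}$ and every tail event
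${\cal T}\subset{\cal T}_j$, we have
$\mu({\cal E}\cap{\cal T})=\nu_j({\cal E})\,\mu({\cal T})$.
\end{lemma}
\pf Consider the open circuits of $\LL$ of height $j$ that lie in $[-n,n]^2$
and surround the origin. Let $\Gamma_n$ be the outermost one, if there is any.
For a fixed circuit $\Gamma$, the event $\{\Gamma_n=\Gamma\}\cap{\cal T}$
depends only on the configuration on and outside $\Gamma$. The weight of a
plaquette bisected by $\Gamma$ is the product of an inside factor and an
outside factor. So by the Gibbs property, given this event, the inside has law
$\nu_{j,\Gamma}$. By Lemma \ref{L:one}, almost surely on ${\cal T}$, the
circuit $\Gamma_n$ exists for large $n$ and its inside exhausts the plane. Sum
over $\Gamma$, let $n\to\infty$, and use (\ref{E:conv}). \qed

It remains to show that $H=0$.

\begin{lemma}\label{L:irr}
An orthogonal projection on ${\cal H}$ that commutes with $A_\la$, with $T(0)$
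and with all the $P_m$ is $0$ or $1$.
\end{lemma}
\pf The projection commutes with the spectral projections of $D$. It therefore
commutes with every coefficient of $\Phi_\pm(\zeta)$, as these are sums of
homogeneous blocks of $T(0)$. It also preserves the line
${\mathbb C}|0\rangle=\ker D\cap P_0{\cal H}$. Replacing it by its complement
if necessary, we may assume that it fixes $|0\rangle$. Its range then contains
the span ${\cal F}'$ of all vectors obtained from $|0\rangle$ by applying
coefficients of $\Phi_\pm(\zeta)$.

We have $|1\rangle\in{\cal F}'$ by the normalization. Since
$f_1|0\rangle=f_0|1\rangle=0$, the relations (\ref{E:R3}) give
$$
\Phi_+(\zeta)|0\rangle=x\zeta f_1\Phi_-(\zeta)|0\rangle,\qquad
\Phi_-(\zeta)|1\rangle=x\zeta f_0\Phi_+(\zeta)|1\rangle .
$$
The coefficients of $\zeta$ show that $f_1|1\rangle$ and $f_0|0\rangle$ lie in
${\cal F}'$. By (\ref{E:R3}) again, we can move $f_i$ to the right through any
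product of coefficients, at the cost of other such products. So
$f_i{\cal F}'\subset{\cal F}'$, and hence ${\cal F}'={\cal F}$. \qed

\begin{lemma}\label{L:erg}
Almost surely under $\mu$, the averages
$\frac1n\sum_{k=1}^nx^{2h(k,0)}$ converge to $1$.
\end{lemma}
\pf By (\ref{E:char}),
$$
\mu(x^{2h(0)})=\sum_{m\in\Z}x^{m(m+1)}\Big/\sum_{m\in\Z}x^{m(m-1)}=1 .
$$
By the ergodic theorem, the averages along the right and the left half-line
converge almost surely to the same limit $Y$, and $\mu(Y)=1$. We must show
that $Y$ is constant.

By (\ref{E:unit}), the operators $\Pi[w]=S[w]^*S[w]$ are projections. They are
mutually orthogonal for words of equal length, and
$\sum_k\Pi[k,w]=\Pi[w]$. They therefore extend to a projection valued measure
$\Pi$ on the set of one-sided paths $(\dots,w_{-1},w_0)$.

Let $w,w'$ be words with the same last letter. Apply Proposition \ref{P:cons}
to the word obtained by gluing $w$ to $\bar w'$ at this letter, and use
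$S[\bar w']A_\la=A_\la S[w']^*$. Its probability is
$Z^{-1}\tr(\Pi[w]A_\la\Pi[w']A_\la)$. Hence, for Borel sets $J,J'$ of paths,
\begin{equation}\label{E:two}
\mu\big((h(k,0))_{k\leq0}\in J,\ (h(-k,0))_{k\leq0}\in J'\big)
=Z^{-1}\tr\big(\Pi(J)A_\la\Pi(J')A_\la\big).
\end{equation}

Fix a real number $y$. Let $J$ be the set of paths for which
$\frac1n\sum_{k=1}^nx^{2w_{-k}}$ converges to a limit greater than $y$. The
left and right limits agree, so (\ref{E:two}) vanishes when $J'$ is the
complement of $J$. That is, the Hilbert--Schmidt norm of
$(1-\Pi(J))A_\la\Pi(J)$ is zero. So $\Pi(J)$ commutes with $A_\la$.

It commutes with the $P_m$, which are values of $\Pi$. For a word $w$ ending
in $k'=l\pm1$, (\ref{E:unit}) gives
$$
S[k,l]\,\Pi[w,l]=\delta_{kk'}\,\Pi[w]\,S[k,l].
$$
This relation extends from cylinder sets to Borel sets. Appending a letter to
a path does not affect whether it lies in $J$. So $\Pi(J)$ commutes with every
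$S[k,l]$, and hence with $T(0)$.

By Lemma \ref{L:irr}, $\Pi(J)$ is $0$ or $1$. Thus $\mu(Y>y)$ is $0$ or $1$
for every $y$, and $Y$ is constant. \qed

We are now ready for the key relation.

\medskip
\noindent{\it Proof of (\ref{E:key}).} The event $\{H=j\}$ is translation
invariant. By Lemma \ref{L:erg} and the ergodic theorem,
$$
\mu\big(x^{2h(0)}\,{\bf 1}_{H=j}\big)=\mu(H=j).
$$
On the other hand, Lemma \ref{L:mix} and translation invariance show that,
given $H=j$, the measure $\mu$ is the mean of $\nu_j$ and its translate by
$(1,0)$. By (\ref{E:nest}), the left side is then $x^{2j}\mu(H=j)$. Therefore
$\mu(H=j)=0$ for $j\neq0$.

So $H=0$ almost surely, and the event that $h$ is even coincides with
${\cal T}_0$ up to a null set. Lemma \ref{L:mix} with ${\cal T}={\cal T}_0$
gives $\mu^{\rm ev}=\nu_0$. For a general ${\cal T}$ it shows that under
$\mu^{\rm ev}$ every tail event is independent of every local event. Hence the
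tail is trivial. This proves (\ref{E:key}), and with it Theorem \ref{T:main}.
\qed

\end{document}
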